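\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\title{Infinite-dimensional homology of Torelli Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\rat}{\mathbb{Q}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fii}{\mathfrak{i}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\gr}{\mathfrak{gr}}
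\newcommand{\tor}{\mathcal{I}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\begin{abstract}
The Torelli Lie algebra of a surface of genus $g\geq 3$ is finitely presented, by work of Hain, and it is known to be Koszul in a range of weights that grows with $g$. We consider whether, for fixed $g$, its homology is finite-dimensional in every degree.

The answer is negative for all $g \geq 7$: the homology is infinite-dimensional in every degree $j\geq 2g-2$. For the Lie algebra associated to the IA-automorphism group of a free group of rank $n \geq 7$, the same holds in every degree $j \geq n-1$.

The classes are detected by an algebraic family of cocycles, each a product of three determinants. The corresponding cycles are constructed using only relations of weight two.
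\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the finiteness properties of the Lie algebras attached to Torelli groups. For a group $G$ with lower central series $\gamma_\bullet G$, write
\[
\gr (G) := \bigoplus_{k \geq 1} (\gamma_k G/ \gamma_{k+1} G) \otimes \rat
\]
for the associated graded Lie algebra; the index $k$ is called the {\em weight}. When $G$ is the Torelli group of a surface of genus $g$, this is the {\em Torelli Lie algebra} $\ft$. It is the source of the Johnson homomorphism and it determines the Malcev completion of $G$ (see \cite{Hai20} and \cite{Kun26} for surveys).

For $g \geq 3$, Johnson \cite{Joh85} calculated $H_1(\ft)$ and Hain \cite{Hai97} proved that $\ft$ is finitely presented, so that $H_2(\ft)$ is also finite-dimensional. Hain asked whether the Torelli Lie algebra is Koszul \cite{Hai20}. Kupers and Randal-Williams \cite{KRW23} and Felder, Naef and Willwacher \cite{FNW23} showed that this is true stably: in weights that are small compared to $g$, the homology $H_j(\ft)$ is concentrated in weight $j$. For fixed genus, these results say nothing about large weights. In particular they leave open a much weaker property than Koszulity:
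\[
\mbox{\em for fixed $g$, is $H_j (\ft)$ finite-dimensional for every $j$?}
\]
Equivalently, is $\ft$ of type $FP_\infty$? We show that it is not. Below, $H_j(-)_k$ denotes the part of weight $k$.

\begin{THM}
\label{THMA}
Let $\ft$ be the Torelli Lie algebra of a surface of genus $g \geq 7$ that is closed, has one marked point or has one boundary component. Then $H_j (\ft)$ is infinite-dimensional for every $j \geq 2g-2$.

More precisely, setting $r := \lfloor j/(2g-2) \rfloor$, there exists $C>0$ such that $\dim H_j (\ft)_k \geq C k^{2r-1}$ for all sufficiently large $k$.
\end{THM}

The argument also applies to the kernel $\IA_n$ of the action of $\mathrm{Aut}(F_n)$ on the abelianization of the free group $F_n$, and to its image $\IO_n$ in $\mathrm{Out}(F_n)$. In this case the classes start in degree $n-1$.

\begin{THM}
\label{THMB}
For $n \geq 7$, let $\g$ be $\gr (\IA_n)$ or $\gr(\IO_n)$. Then $H_j (\g)$ is infinite-dimensional for every $j \geq n-1$.

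More precisely, setting $r := \lfloor j/(n-1) \rfloor$, there exists $C>0$ such that $\dim H_j (\g)_k \geq C k^{2r-1}$ for all sufficiently large $k$.
\end{THM}

Both statements are instances of Theorem \ref{thm:main}. They should be compared with what is known for the groups. Akita \cite{Aki01} proved that the total rational homology of the Torelli group $\tor_g$ of a closed surface is infinite-dimensional for $g \geq 7$. Bestvina, Bux and Margalit \cite{BBM10} showed that $\tor_g$ has cohomological dimension $3g-5$ and that its top homology is not finitely generated; Gaifullin \cite{Gai18} extended the latter to all degrees from $2g-3$ to $3g-5$. Likewise, $\IO_n$ has cohomological dimension $2n-4$ and its top homology is not finitely generated \cite{BBM07}. These results do not transfer to the Lie algebras, since the comparison between the homology of a group and that of its Malcev completion is only controlled in degrees at most two. Indeed, Theorems \ref{THMA} and \ref{THMB} provide classes in all degrees above the cohomological dimension of the group.

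Theorem \ref{THMA} has a counterpart for the completion $\mathcal{G}_g$ of the mapping class group of a closed surface relative to $\Sp_{2g}$.

\begin{COR}
\label{COR}
For $g \geq 7$ and $j \geq 2g-2$:
\begin{enumerate}
\item
the Malcev Lie algebra of $\tor_g$ has infinite-dimensional continuous cohomology in degree $j$;
\item
$H^j (\mathcal{G}_g ; M) \neq 0$ for infinitely many irreducible representations $M$ of $\Sp_{2g}$.
\end{enumerate}
\end{COR}

We make no assertion about the degrees between $3$ and the stated bounds, nor about the homology of the groups themselves.

\subsection{Methods and further results}

The proofs use the description of symplectic derivations by trees, due to Kontsevich \cite{Kon93}. We fix one vector $y$ in the homology of the surface and consider trees with three distinguished leaves, all other leaves being labelled by $y$. The leaves labelled $y$ are recorded by a polynomial in three variables $t_1,t_2,t_3$ with $t_1+t_2+t_3=0$. There are then two independent steps.

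The first step (Section \ref{sect:cocycles}) constructs cocycles. Evaluating the polynomial at a point $s=(s_1,s_2,s_3)$ gives an element of $W^{\otimes 3}$, where $W$ has dimension $2g-2$. The product of the three determinants is an alternating form of degree $2g-2$ on $W^{\otimes 3}$. It yields a cocycle $c_s$, the essential point being that $s_1+s_2+s_3=0$. This construction has no stable analogue, since the determinant depends on the genus.

The second step (Section \ref{sect:tripods}) constructs cycles. The difficulty is that $\ft$ is only known through generators and relations. We show that, for suitable labels, the bracket of two such elements vanishes in $\ft$ itself as soon as the associated polynomial in six variables is divisible by certain linear forms $t_\mu + t'_\nu$. The proof introduces an auxiliary index, as in the usual manipulations of the Steinberg relations \cite[Section 5]{Mil71}. This is the origin of the hypothesis $g \geq 7$.

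The cycles and cocycles are paired in Section \ref{sect:pairing}. The outcome is reminiscent of the theory of metabelian Lie algebras, where finiteness properties are governed by exterior powers of a module over a polynomial ring (see \cite{BG99}).

For the image of the Johnson homomorphism the auxiliary index is not needed, which gives:

\begin{THM}
\label{THMC}
Let $\fj$ be the image, under the Johnson homomorphism, of one of the Lie algebras of Theorem \ref{THMA} with $g \geq 4$ (respectively of Theorem \ref{THMB} with $n \geq 4$). Then $H_j(\fj)$ is infinite-dimensional whenever $j$ is a positive multiple of $2g-2$ (respectively of $n-1$).
\end{THM}

\tableofcontents

\part{Preliminaries}

\section{Background}
\label{sect:background}

This section fixes notation and states the known results that are used. Surfaces and free groups are placed in a common framework.

\subsection{Notation and conventions}

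The ground field is $\rat$. A graded Lie algebra is written $\g = \bigoplus_{k \geq 1} \g(k)$. Its homology is that of the Chevalley--Eilenberg complex $\Lambda^\bullet \g$. A $j$-cochain is an arbitrary linear form on $\Lambda^j \g$, not necessarily supported in finitely many weights. Cochains are multiplied by the shuffle formula, and a product of cocycles is a cocycle.

\begin{nota}
For an integer $N \geq 3$, denote by:
\begin{enumerate}
\item
$H$ the symplectic vector space with basis $a_0, b_0, \ldots , a_N, b_N$, where $a_i \cdot b_i = 1 = - b_i \cdot a_i$ and the other products of basis vectors are zero;
\item
$y$ the vector $a_0$;
\item
$X$ the span of $a_1, \ldots, a_N$, $X'$ the span of $b_1, \ldots , b_N$, and $W := X \oplus X'$;
\item
$L$ the free Lie algebra on $H$, and $\omega := \sum_{i=0}^N [a_i, b_i] \in L$;
\item
$\h = \bigoplus_{k \geq 1} \h (k)$ the Lie algebra of derivations of $L$ of positive degree that annihilate $\omega$.
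\end{enumerate}
\end{nota}

\subsection{Trees and symplectic derivations}

Let $\mathcal{T}$ be the quotient of $L \otimes L$ by the relations
\[
\langle u, v \rangle = \langle v, u \rangle, \qquad \langle [u,v], w \rangle = \langle u, [v,w] \rangle,
\]
where $\langle u,v \rangle$ is the class of $u \otimes v$. It is spanned by unitrivalent trees with leaves labelled by elements of $H$. Given a leaf $\ell$ of a tree $T$, with label $x_\ell$, rooting $T$ at $\ell$ gives $T_\ell \in L$ such that $T = \langle x_\ell, T_\ell \rangle$. A derivation $D$ of $L$ acts on $\mathcal{T}$ by $D \langle u, v \rangle = \langle Du , v \rangle + \langle u, Dv \rangle$.

\begin{prop}
\label{prop:trees}
\cite{Kon93,CV03}
For $k \geq 1$, sending a tree $T$ to the derivation $D_T$ given on $x \in H$ by
\[
D_T (x) = \sum_\ell (x_\ell \cdot x) \, T_\ell
\]
defines an $\Sp(H)$-equivariant isomorphism from the span of the trees with $k+2$ leaves onto $\h(k)$. For $D \in \h$, one has $[D, D_T] = D_{DT}$.
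\end{prop}

From now on, $T$ is identified with $D_T$. In particular $\h(1) \cong \Lambda^3 H$, with $\langle x, [x',x''] \rangle$ corresponding to $x \wedge x' \wedge x''$.

\begin{lem}
\label{lem:ideal}
The subspace $\fii := \{ \langle u, \omega \rangle \ | \ u \in L \}$ is an ideal of $\h$. It contains every element of $\h$ that induces an inner derivation of $L/(\omega)$.
\end{lem}

\begin{proof}
The first assertion holds because $D \omega = 0$ for $D \in \h$. For the second, it suffices to consider $T \in \h (k)$. The formula for $D_T$ gives
\[
(k+2)\, T = \sum_{i=0}^N \big( \langle a_i , D_T (b_i) \rangle - \langle b_i, D_T (a_i) \rangle \big).
\]
Suppose that $D_T (x) \equiv [u,x]$ modulo $(\omega)$ for all $x \in H$. Then the right hand side is $-2 \langle u, \omega \rangle$ modulo $\langle L, (\omega) \rangle$. By the defining relations of $\mathcal{T}$, the latter space is $\langle L, \omega \rangle$.
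\end{proof}

Let $V$ be the span of $a_0, \ldots , a_N$, with free Lie algebra $L(V)$. The trees with one leaf labelled by some $b_i$ and all other labels in $V$ span a Lie subalgebra of $\h$. Restriction identifies it with the Lie algebra of derivations of $L(V)$ of positive degree, the inverse being
\begin{equation}
\label{eqn:lift}
D \mapsto - \sum_{i=0}^N \langle b_i, D (a_i) \rangle .
\end{equation}
This sends the inner derivation $\ad (u)$ to $- \langle u, \omega \rangle$, which lies in $\fii$.

\subsection{The two cases}

\begin{nota}
\label{nota:cases}
A Lie algebra $\g$, a morphism $\tau : \g \rightarrow \h$, an algebraic group $\Gamma \subset \Sp(H)$ and subspaces $W_1, W_2, W_3 \subset W$ of the same dimension $d$ are defined in two cases.
\begin{enumerate}
\item[(S)]
$\g$ is the Torelli Lie algebra of a surface of genus $g = N+1$ with one boundary component and $\tau$ is the Johnson homomorphism; $\Gamma = \Sp (H)$, $(W_1,W_2,W_3) = (W,W,W)$ and $d = 2N$.
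\item[(F)]
$\g = \gr (\IA_n)$ with $n = N+1$ and $\tau$ is the Johnson homomorphism followed by (\ref{eqn:lift}); $\Gamma = \mathrm{SL}(V)$, $(W_1,W_2,W_3) = (X,X,X')$ and $d = N$.
\end{enumerate}
In both cases, $\fj$ denotes the image of $\tau$.
\end{nota}

The following is all that the construction requires from the theory of Torelli groups.

\begin{prop}
\label{prop:input}
\
\begin{enumerate}
\item
\label{item:one}
The map $\tau$ is injective on $\g(1)$. Its image is $\h(1)$ in case (S) and the span of the $\langle a_i, [a_j, b_k] \rangle$ in case (F).
\item
\label{item:action}
The action of $\Gamma (\zed)$ on $\g$ extends to an algebraic action of $\Gamma$ by automorphisms, for which $\tau$ is equivariant.
\item
\label{item:two}
Suppose that $N \geq 6$. The kernel of $\tau$ on $\g(2)$ is a trivial representation of $\Gamma$ in case (S) and is zero in case (F).
\end{enumerate}
\end{prop}

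\begin{proof}
Statement (\ref{item:one}) is due to Johnson \cite{Joh85} in case (S), and to Cohen--Pakianathan, Farb and Kawazumi in case (F) (see \cite{Pet05,Kun26}). It implies that $\g$ is the quotient of the free Lie algebra on an algebraic representation by a $\Gamma(\zed)$-stable graded ideal. Thus (\ref{item:action}) follows from the Zariski density of $\Gamma (\zed)$. Statement (\ref{item:two}) is contained in the presentations of Hain \cite{Hai97} and of Habegger and Sorger \cite{HS00} in case (S), and is due to Pettet \cite{Pet05} in case (F).
\end{proof}

\begin{defn}
\label{defn:admissible}
A graded quotient $\g'$ of $\g$ is {\em admissible} if $\tau$ maps the kernel of $\g \twoheadrightarrow \g'$ into $\fii$.
\end{defn}

\begin{rem}
\label{rem:admissible}
All the Lie algebras in Theorems \ref{THMA}, \ref{THMB} and \ref{THMC} are admissible quotients. Indeed, capping the boundary, forgetting the marked point and passing from $\IA_n$ to $\IO_n$ induce surjections of Torelli groups, hence of the associated Lie algebras. These are compatible with the Johnson homomorphisms, which take values in the outer derivations of $L/(\omega)$ for a closed surface and in those of $L(V)$ for $\IO_n$. The claim therefore follows from Lemma \ref{lem:ideal} and the observation following (\ref{eqn:lift}).
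\end{rem}

\part{Cocycles and cycles}

\section{Determinant cocycles}
\label{sect:cocycles}

The aim of this section is to construct a two-parameter family of $d$-cocycles on $\fj/ (\fj \cap \fii)$. Here $N \geq 3$ is arbitrary.

\subsection{The depth grading}

\begin{defn}
A tree labelled by basis vectors, with $p$ labels in $W$ and $q$ labels equal to $b_0$, has {\em depth} $p + 2q - 2$.
\end{defn}

Equivalently, the depth is the weight, minus the number of labels $y$, plus the number of labels $b_0$. This defines a Lie algebra grading of $\h$, for which $\fii$ is a graded ideal.

By Proposition \ref{prop:input}, $\fj(1)$ is spanned by trees of non-negative depth. Since it generates $\fj$, there is a decomposition by depth $\fj = \bigoplus_{e \geq 0} \fj^e$. The subalgebra $\fj^0$ is generated by the trees
\[
D = \langle y, [w,w'] \rangle,
\]
where $w, w' \in W$ in case (S) and $w \in X$, $w' \in X'$ in case (F). As a derivation, such a tree is given by
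\begin{equation}
\label{eqn:depth_zero}
D(y) = 0, \qquad D(b_0) = [w,w'], \qquad D(x) = [y, Bx] \quad (x \in W),
\end{equation}
where $B \in \mathrm{End}(W)$ is defined by $Bx = (w' \cdot x) w - (w \cdot x) w'$.

\begin{rem}
\label{rem:trace}
In both cases, $B$ preserves each $W_\mu$ and $\tr (B|_{W_\mu})$ is independent of $\mu$. In case (F), the traces on $X$ and on $X'$ are both equal to $-w \cdot w'$.
\end{rem}

\subsection{Evaluating trees of depth one}

\begin{nota}
Let $R := \rat [t_1,t_2,t_3]/(t_1+t_2+t_3)$. A {\em regular point} is a triple $s = (s_1,s_2,s_3)$ of non-zero rational numbers with sum zero. For $\sigma \in \sym_3$, set $s_\sigma := (s_{\sigma(1)}, s_{\sigma(2)}, s_{\sigma(3)})$.
\end{nota}

Fix a regular point $s$. In $\mathfrak{gl}_3$, let $e_1, e_2, e_3$ be the matrix units in positions $(1,2)$, $(2,3)$, $(3,1)$ and let $A := \mathrm{diag}(s_1, 0, -s_2)$. Then $[A, e_\mu] = s_\mu e_\mu$ and $\ad (A)$ is invertible on the off-diagonal matrices. The brackets $[e_\mu, e_\nu]$ are off-diagonal.

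It follows that, for $\xi = (\xi_1,\xi_2,\xi_3) \in (W^*)^3$, there is a unique morphism of Lie algebras $\rho_\xi : L \rightarrow \mathfrak{gl}_3$ such that
\[
\rho_\xi (y) = A, \qquad
\rho_\xi (x) = \sum_{\mu=1}^3 \xi_\mu (x) e_\mu \quad (x \in W), \qquad
\rho_\xi (b_0) \mbox{ is off-diagonal}, \qquad
\rho_\xi (\omega) = 0 .
\]
Following Kontsevich \cite{Kon93}, associate to $T = \langle u, v \rangle$ the function $f_T (\xi) := \tr \big( \rho_\xi (u) \rho_\xi (v) \big)$. This is well defined on $\mathcal{T}$ and is zero for $T \in \fii$.

\begin{lem}
\label{lem:trilinear}
If $T$ has depth one, then $f_T$ is trilinear in $(\xi_1,\xi_2,\xi_3)$, hence defines an element of $W^{\otimes 3}$.
\end{lem}

\begin{proof}
The matrix $\rho_\xi (x)$ is linear in $\xi$ for $x \in W$, and $\rho_\xi (b_0)$ is quadratic. Thus $f_T$ is homogeneous of degree three. Conjugation by diagonal matrices shows that $f_T$ is invariant under $\xi_\mu \mapsto \lambda_\mu \xi_\mu$ whenever $\lambda_1 \lambda_2 \lambda_3 = 1$. So each of its monomials has the same degree in $\xi_1$, $\xi_2$ and $\xi_3$.
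\end{proof}

\begin{defn}
Let $\theta_s : \fj \rightarrow W_1 \otimes W_2 \otimes W_3$ be the linear map that is zero on $\fj^e$ for $e \neq 1$ and sends $T \in \fj^1$ to $f_T$. In case (F), $f_T$ is projected to $X \otimes X \otimes X'$ using the decomposition $W = X \oplus X'$.
\end{defn}

\begin{lem}
\label{lem:equivariance}
For $D$ and $B$ as in (\ref{eqn:depth_zero}) and $T \in \fj^1$,
\[
\theta_s ([D,T]) = \big( s_1 B \otimes 1 \otimes 1 + s_2 \, 1 \otimes B \otimes 1 + s_3 \, 1 \otimes 1 \otimes B \big) \, \theta_s (T).
\]
\end{lem}

\begin{proof}
Let $\dot{\rho}$ be the derivative of $\rho_\xi$ in the direction $\dot{\xi}_\mu = s_\mu \, \xi_\mu \circ B$. Both $\dot{\rho}$ and $\rho_\xi \circ D$ are derivations $L \rightarrow \mathfrak{gl}_3$ along $\rho_\xi$, and both annihilate $\omega$. By (\ref{eqn:depth_zero}), they agree on $y$ and on $W$, and both send $b_0$ to an off-diagonal matrix.

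Applying their difference to $\omega$ shows that its value on $b_0$ commutes with $A$, hence is zero. Therefore $\dot{\rho} = \rho_\xi \circ D$. Since $[D,T] = DT$ by Proposition \ref{prop:trees}, the function $f_{[D,T]}$ is the derivative of $f_T$ in the direction $\dot{\xi}$. This gives the formula in $W^{\otimes 3}$. In case (F), the projection commutes with the operator, as $B$ preserves $X$ and $X'$.
\end{proof}

\begin{lem}
\label{lem:value}
For $w_1,w_2,w_3 \in W$ and $p = t_1^{m_1} t_2^{m_2} t_3^{m_3}$, let
$T = \langle \ad(y)^{m_1} w_1 , [\ad(y)^{m_2} w_2, \ad(y)^{m_3} w_3] \rangle$. Then
\[
f_T (\xi) = \sum_{\sigma \in \sym_3} \sgn (\sigma) \, p(s_\sigma) \, \xi_{\sigma(1)} (w_1) \, \xi_{\sigma(2)} (w_2) \, \xi_{\sigma(3)} (w_3).
\]
\end{lem}

\begin{proof}
One has $\rho_\xi (\ad(y)^m w) = \sum_\mu s_\mu^m \xi_\mu (w) e_\mu$. The form $\tr (e_\lambda [e_\mu, e_\nu])$ is alternating in $(\lambda, \mu, \nu)$ and $\tr (e_1 [e_2,e_3]) = 1$.
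\end{proof}

\subsection{The cocycles}

Let $\det$ denote the determinant on $W_\mu$ with respect to its basis of vectors $a_i$, $b_i$, taken in any order. Define a $d$-linear form $\delta$ on $W_1 \otimes W_2 \otimes W_3$ by
\[
\delta (x_1 \otimes x'_1 \otimes x''_1, \ldots , x_d \otimes x'_d \otimes x''_d)
:=
\det (x_1, \ldots , x_d) \det (x'_1, \ldots , x'_d) \det (x''_1, \ldots , x''_d).
\]
Exchanging two arguments introduces three signs, so $\delta$ is alternating.

\begin{prop}
\label{prop:cocycle}
For each regular point $s$, the formula
\[
c_s (T_1 \wedge \ldots \wedge T_d) := \delta \big( \theta_s (T_1), \ldots , \theta_s (T_d) \big)
\]
defines a $d$-cocycle on $\fj / (\fj \cap \fii)$.
\end{prop}

\begin{proof}
The map $\theta_s$ vanishes on $\fj \cap \fii$, so it suffices to show that $c_s$ is a cocycle on $\fj$. It is supported on $\Lambda^d \fj^1$. As all depths are non-negative, its coboundary can only be non-zero on $\fj^0 \otimes \Lambda^d \fj^1$. There it vanishes if and only if $c_s$ is invariant under the action of $\fj^0$ on $\Lambda^d \fj^1$.

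Invariance can be checked on the generators $D$ of $\fj^0$. By Lemma \ref{lem:equivariance} and Remark \ref{rem:trace}, the form $c_s$ is an eigenvector for $D$ with eigenvalue, up to sign,
\[
\sum_{\mu=1}^3 s_\mu \, \tr (B|_{W_\mu}) = (s_1+s_2+s_3) \, \tr (B|_{W_1}) = 0 .
\qedhere
\]
\end{proof}

\section{Tripods and their brackets}
\label{sect:tripods}

We now work in $\g$ rather than in its image; throughout the section $N \geq 6$. The result required later is Proposition \ref{prop:bracket}. The space $\g(1)$ is identified with its image under $\tau$, and all {\em indices} belong to $\{1, \ldots , N\}$.

\subsection{Relations of weight two}

\begin{nota}
For indices $l,m$, set $u_{ml} := - \langle y, [a_m, b_l] \rangle \in \g(1)$ and $\partial_m := \ad (u_{mm})$. For $l \neq m$, let $E_{ml}$ be the element of the Lie algebra of $\Gamma$ such that $a_l \mapsto a_m$, $b_m \mapsto - b_l$ and the other basis vectors are sent to zero.
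\end{nota}

By Proposition \ref{prop:input}, $E_{ml}$ acts on $\g$ as a derivation. By (\ref{eqn:depth_zero}), the derivation $\tau (u_{ml})$ satisfies
\begin{equation}
\label{eqn:u}
a_l \mapsto [y, a_m], \qquad b_m \mapsto [y, b_l],
\end{equation}
and it annihilates $y$ and the other basis vectors of $W$.

\begin{defn}
A {\em tripod} is a triple $Y = (w_1,w_2,w_3)$ with $w_\mu \in \{ a_{i_\mu}, b_{i_\mu} \}$, where the indices $i_1,i_2,i_3$ are distinct. In case (F), we require that $w_1, w_2 \in X$ and $w_3 \in X'$. The $w_\mu$ are the {\em legs} of $Y$. The element $\langle w_1, [w_2,w_3] \rangle \in \g(1)$ is also denoted $Y$.

If $l$ is an index of $Y$ and $m$ is not, $Y^{l \to m}$ denotes the tripod obtained by replacing the index $l$ by $m$.
\end{defn}

\begin{lem}
\label{lem:weight_two}
Let $Y$ and $Z$ be tripods, $Y$ having indices $i_1,i_2,i_3$. The following hold in $\g(2)$.
\begin{enumerate}
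\item
\label{rel:uu}
$[u_{ii}, u_{ml}] = 0$ if $i \notin \{l,m\}$.
\item
\label{rel:zero}
$[u_{ml}, Y] = 0$ if neither $a_l$ nor $b_m$ is a leg of $Y$.
\item
\label{rel:sum}
$(\partial_{i_1} + \partial_{i_2} + \partial_{i_3}) Y = 0$.
\item
\label{rel:a}
$[u_{ml}, Y] = \partial_m Y^{l \to m}$ if $a_l$ is a leg of $Y$ and $m$ is not an index of $Y$.
\item
\label{rel:b}
$[u_{ml}, Y] = \partial_l Y^{m \to l}$ if $b_m$ is a leg of $Y$ and $l$ is not an index of $Y$.
\item
\label{rel:disjoint}
$[Y,Z]=0$ if $Y$ and $Z$ have no index in common.
\end{enumerate}
\end{lem}

\begin{proof}
After applying $\tau$, each identity follows from Proposition \ref{prop:trees} and (\ref{eqn:u}). For (\ref{rel:sum}), one uses in addition that $\langle [y,v], v' \rangle + \langle v, [y,v'] \rangle = 0$. By Proposition \ref{prop:input}, this completes the proof in case (F).

In case (S), the difference of the two sides of each identity lies in a weight space for the diagonal torus of $\Sp(H)$. The associated character is non-trivial: it involves $y$ in the first five identities, and six distinct indices in the last. Since the kernel of $\tau$ on $\g(2)$ is a trivial representation, the difference is zero.
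\end{proof}

By (\ref{rel:uu}), the derivations $\partial_i$ commute with each other. Together with (\ref{rel:sum}), this allows the following definition.

\begin{defn}
For a tripod $Y$ with indices $i_1,i_2,i_3$ and $p \in R$, set
\[
Y(p) := p (\partial_{i_1}, \partial_{i_2}, \partial_{i_3}) \, Y \ \in \g .
\]
\end{defn}

\begin{rem}
\label{rem:Yp}
\
\begin{enumerate}
\item
If $i$ is not an index of $Y$, then $\partial_i Y(p) = 0$, by Lemma \ref{lem:weight_two} (\ref{rel:zero}).
\item
If $p$ is a monomial of degree $m$, then $Y(p)$ has weight $m+1$. By (\ref{eqn:u}), $\tau Y(p)$ is the tree of depth one appearing in Lemma \ref{lem:value}.
\end{enumerate}
\end{rem}

\begin{lem}
\label{lem:action}
Let $l \neq m$ be indices, at most one of which is an index of the tripod $Y=(w_1,w_2,w_3)$, and let $p \in R$.
\begin{enumerate}
\item
If $w_\mu = a_l$, then $E_{ml} Y(p) = Y^{l \to m} (p)$ and $[u_{ml}, Y(p)] = Y^{l \to m} (t_\mu p)$.
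\item
If $w_\mu = b_m$, then $E_{ml} Y(p) = - Y^{m \to l} (p)$ and $[u_{ml}, Y(p)] = Y^{m \to l} (t_\mu p)$.
\item
If neither $a_l$ nor $b_m$ is a leg of $Y$, then $E_{ml} Y(p) = 0 = [u_{ml}, Y(p)]$.
\end{enumerate}
\end{lem}

\begin{proof}
At least two legs of $Y$ have indices outside $\{l,m\}$. The algebra $R$ is generated by any two of the $t_\nu$, so $p$ can be written as a polynomial in the variables attached to these two legs. For $i \notin \{l,m\}$, the derivation $\partial_i$ commutes with $E_{ml}$, because $E_{ml} u_{ii} = 0$. It also commutes with $\ad (u_{ml})$, by Lemma \ref{lem:weight_two} (\ref{rel:uu}).

This reduces to the case $p=1$. The formulae for $E_{ml}$ are then clear, and those for $u_{ml}$ are given by Lemma \ref{lem:weight_two} (\ref{rel:a}), (\ref{rel:b}) and (\ref{rel:zero}).
\end{proof}

\subsection{Vanishing of brackets}

\begin{nota}
For tripods $Y = (w_1,w_2,w_3)$ and $Z = (z_1,z_2,z_3)$, possibly equal, denote by:
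\begin{enumerate}
\item
$\beta_{Y,Z} : R \otimes R \rightarrow \g$ the linear map $p \otimes q \mapsto [Y(p), Z(q)]$;
\item
$\Delta_{Y,Z} \in R \otimes R$ the product of the linear forms $t_\mu + t'_\nu$ over the pairs $(\mu, \nu)$ such that $w_\mu \cdot z_\nu \neq 0$. Here $t_\mu$ and $t'_\nu$ are the variables of the first and second tensor factors; the empty product is $1$.
\end{enumerate}
\end{nota}

\begin{prop}
\label{prop:bracket}
The map $\beta_{Y,Z}$ vanishes on the ideal of $R \otimes R$ generated by $\Delta_{Y,Z}$.
\end{prop}

\begin{proof}
The proof is by induction on the number of indices common to $Y$ and $Z$.

Suppose that there are none. By Remark \ref{rem:Yp}, the $\partial_i$ attached to each tripod annihilate all the elements obtained from the other. Hence $[Y(p),Z(q)]$ is obtained by applying a polynomial in the $\partial_i$ to $[Y,Z]$. This is zero, by Lemma \ref{lem:weight_two} (\ref{rel:disjoint}).

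Now suppose that $w_\mu$ and $z_\nu$ have the same index $m$. The two tripods involve at most five indices and $N \geq 6$, so there is an index $l$ belonging to neither. Set $\widetilde{Y} := Y^{m \to l}$ and $\widetilde{Z} := Z^{m \to l}$. The inductive hypothesis applied to $(\widetilde{Y},Z)$ gives
\begin{equation}
\label{eqn:induct}
\beta_{\widetilde{Y},Z} (F) = 0 \quad \mbox{for all } F \in (\Delta_{\widetilde{Y},Z}).
\end{equation}
We apply derivations to this equality, using Lemma \ref{lem:action}.

If $w_\mu = z_\nu = a_m$, applying $E_{ml}$ gives $\beta_{Y,Z}(F) = 0$. If $w_\mu = z_\nu = b_m$, applying $E_{lm}$ gives $-\beta_{Y,Z}(F)=0$. In both situations $\Delta_{Y,Z} = \Delta_{\widetilde{Y},Z}$, so the result follows.

Otherwise, after exchanging $Y$ and $Z$ if necessary, $w_\mu = a_m$ and $z_\nu = b_m$. Then $\Delta_{Y,Z} = (t_\mu + t'_\nu) \Delta_{\widetilde{Y},Z}$. Applying $E_{ml}$ and $\ad (u_{ml})$ to (\ref{eqn:induct}) gives, for all $F \in (\Delta_{\widetilde{Y},Z})$:
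\begin{eqnarray*}
\beta_{Y,Z} (F) - \beta_{\widetilde{Y}, \widetilde{Z}} (F) &=& 0 \\
\beta_{Y,Z} (t_\mu F) + \beta_{\widetilde{Y}, \widetilde{Z}} (t'_\nu F) &=& 0 .
\end{eqnarray*}
Replacing $F$ by $t'_\nu F$ in the first equation and adding the second, one obtains $\beta_{Y,Z} ((t_\mu + t'_\nu) F) = 0$. This completes the inductive step.
\end{proof}

\subsection{The cycles}

\begin{nota}
\label{nota:Phi}
For a sequence of tripods $Y_1, \ldots , Y_j$, denote by:
\begin{enumerate}
\item
$\Phi : R^{\otimes j} \rightarrow \Lambda^j \g$ the linear map $p_1 \otimes \ldots \otimes p_j \mapsto Y_1 (p_1) \wedge \ldots \wedge Y_j (p_j)$;
\item
$\Delta \in R^{\otimes j}$ the product over $\alpha < \alpha'$ of the polynomials $\Delta_{Y_\alpha, Y_{\alpha'}}$, written in the variables of the tensor factors $\alpha$ and $\alpha'$.
\end{enumerate}
\end{nota}

\begin{prop}
\label{prop:cycle}
If $F \in R^{\otimes j}$ is divisible by $\Delta$, then $\Phi(F)$ is a cycle. If $F$ is also homogeneous, this cycle has weight $j + \deg F$.
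\end{prop}

\begin{proof}
The boundary of $\Phi (F)$ is a sum over the pairs $\alpha < \alpha'$. The term indexed by such a pair is obtained by first applying $\beta_{Y_\alpha, Y_{\alpha'}}$ to the corresponding two tensor factors of $F$. It vanishes, by Proposition \ref{prop:bracket}. The weight is given by Remark \ref{rem:Yp}.
\end{proof}

\part{Applications}

\section{Pairing the cocycles with the cycles}
\label{sect:pairing}

The two constructions are combined here to prove the following, from which the results of the Introduction are then deduced.

\begin{thm}
\label{thm:main}
Suppose that $N \geq 6$ and let $\g'$ be an admissible quotient of $\g$, in case (S) or (F). For $j \geq d$ and $r := \lfloor j/d \rfloor$, there exists $C>0$ such that, for all sufficiently large $k$, the image of
\[
H_j (\g)_k \rightarrow H_j (\g')_k
\]
has dimension at least $C k^{2r-1}$.
\end{thm}

Throughout the section, write $j = rd + v$ with $0 \leq v < d$.

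\subsection{The choice of tripods}

Reading indices modulo $N$, the {\em standard family} consists of the following $d$ tripods, where $1 \leq i \leq N$:
\[
\begin{array}{ll}
(a_i, a_{i+1}, a_{i+2}) \mbox{ and } (b_i, b_{i+1}, b_{i+2}) & \mbox{in case (S)}; \\
(a_i, a_{i+1}, b_{i+2}) & \mbox{in case (F)}.
\end{array}
\]
For each $\mu$, the $\mu$th legs of these tripods run through the basis of $W_\mu$. Hence $\delta$ takes the value $\pm 1$ on the $d$ tensors $w_1 \otimes w_2 \otimes w_3$ formed from the standard family.

Consider also the tripods $(a_i, a_{i'}, b_m)$ with $1 \leq i < i' \leq N-2$ and $m \in \{ N-1, N \}$. Their legs are mutually orthogonal. There are $(N-2)(N-3)$ of them, which is at least $2N-1$ when $N \geq 6$. So we can choose $v$ distinct ones, $Z_1, \ldots , Z_v$.

For $1 \leq i \leq v$, let $\varepsilon_i : \fj \rightarrow \rat$ be the projection to $\fj(1) \subset \Lambda^3 H$, followed by taking the coefficient of $Z_i$ in the monomial basis. It vanishes on brackets and on $\fj \cap \fii$, since $\fii (1) = H \wedge \omega$. It is thus a $1$-cocycle on $\fj/(\fj \cap \fii)$. For any tripod $Y$,
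\begin{equation}
\label{eqn:eps}
\varepsilon_i (\tau Y(p)) = p(0) \, \varepsilon_i (Y).
\end{equation}

\begin{nota}
\
\begin{enumerate}
\item
$Y_1, \ldots , Y_j$ is the sequence formed of $r$ copies of the standard family followed by $Z_1, \ldots , Z_v$. The map $\Phi$ and the polynomial $\Delta$ are given by Notation \ref{nota:Phi}.
\item
For a sequence $\mathbf{s} = (s^1, \ldots , s^r)$ of regular points, $c_{\mathbf{s}} := c_{s^1} \wedge \ldots \wedge c_{s^r} \wedge \varepsilon_1 \wedge \ldots \wedge \varepsilon_v$.
\end{enumerate}
\end{nota}

By Proposition \ref{prop:cocycle}, $c_\mathbf{s}$ is a $j$-cocycle on $\fj / (\fj \cap \fii)$. It is pulled back to $\g'$ and to $\g$ without change of notation.

\subsection{Calculating the pairing}

An {\em assignment} is a map
\[
\pi : \{1, \ldots , j\} \rightarrow \big( \{1, \ldots , r\} \times \sym_3 \big) \amalg \{ * \}
\]
such that, for each $\ell$, exactly $d$ elements are sent to $\{ \ell \} \times \sym_3$. It determines a point $x_\pi (\mathbf{s})$ of $\mathrm{Spec} (R^{\otimes j})$, whose $\alpha$th component is $s^\ell_\sigma$ if $\pi (\alpha) = (\ell, \sigma)$ and is $0$ if $\pi (\alpha) = *$. Let $\pi_0$ be the assignment that sends the $\ell$th copy of the standard family to $(\ell, \mathrm{id})$ and the last $v$ elements to $*$.

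\begin{lem}
\label{lem:pairing}
There are rational numbers $\kappa_\pi$, independent of $\mathbf{s}$, such that $\kappa_{\pi_0} = \pm 1$ and, for all $F \in R^{\otimes j}$,
\[
c_\mathbf{s} (\Phi (F)) = \sum_\pi \kappa_\pi \, F (x_\pi (\mathbf{s})).
\]
\end{lem}

\begin{proof}
It suffices to treat $F = p_1 \otimes \ldots \otimes p_j$. The shuffle formula expresses the left hand side as a signed sum over the ordered partitions of $\{1, \ldots , j\}$ into $r$ blocks of size $d$ and one block of size $v$.

On the $\ell$th block, expand $c_{s^\ell}$ using Remark \ref{rem:Yp} and Lemma \ref{lem:value}. This gives a sum over the choices of $\sigma_\alpha \in \sym_3$ for $\alpha$ in the block. Each term is $\prod_\alpha p_\alpha (s^\ell_{\sigma_\alpha})$ multiplied by a constant, which is a value of $\delta$ up to sign. By (\ref{eqn:eps}), the last block contributes $\prod_\alpha p_\alpha (0)$ multiplied by the determinant of the $\varepsilon_i (Y_\alpha)$. This proves the formula.

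For $\pi_0$, each value of $\delta$ is $\pm 1$, by the choice of the standard family. The last determinant is that of the identity matrix.
\end{proof}

\begin{lem}
\label{lem:nonzero}
There is a homogeneous $F_0 \in R^{\otimes j}$, divisible by $\Delta$, such that
\[
\varphi (\mathbf{s}) := \sum_\pi \kappa_\pi \, F_0 (x_\pi (\mathbf{s}))
\]
is a non-zero element of $R^{\otimes r}$.
\end{lem}

\begin{proof}
Take $s^\ell = 10^\ell \cdot (1,2,-3)$. The $3r$ coordinates of $\mathbf{s}$ are distinct and non-zero, so the points $x_\pi (\mathbf{s})$ are pairwise distinct.

We claim that $\Delta$ does not vanish at $x_{\pi_0}(\mathbf{s})$. A linear factor of $\Delta$ never involves two of the $Z_i$, since their legs are mutually orthogonal. Its value is therefore either a coordinate of $\mathbf{s}$ or the sum of two such coordinates, possibly equal. None of these numbers is zero.

By interpolation, there is $G \in R^{\otimes j}$ that takes the value $1$ at $x_{\pi_0} (\mathbf{s})$ and vanishes at the other $x_\pi (\mathbf{s})$. Then $\sum_\pi \kappa_\pi (\Delta G) (x_\pi (\mathbf{s})) \neq 0$. As $\Delta$ is homogeneous, one can take $F_0$ to be a suitable homogeneous component of $\Delta G$.
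\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The elements $q_2 := t_1^2 + t_2^2 + t_3^2$ and $q_3 := t_1 t_2 t_3$ of $R$ are symmetric, algebraically independent and vanish at $0$. For $e \in \{2,3\}$ and $1 \leq i \leq r$, let $P_{e,i} \in R^{\otimes j}$ be the sum of the $j$ copies of $q_e^i$, one in each tensor factor. For every assignment $\pi$,
\[
P_{e,i} (x_\pi (\mathbf{s})) = \overline{P}_{e,i} (\mathbf{s}) := d \sum_{\ell =1}^r q_e (s^\ell)^i .
\]
Up to the factor $d$, the $\overline{P}_{e,i}$ are the first $r$ power sums in each of two sets of $r$ independent variables. They are thus algebraically independent in $R^{\otimes r}$.

Let $\mathcal{P}$ be the graded polynomial algebra on $2r$ generators indexed by the pairs $(e,i)$, the generator $(e,i)$ having degree $ei$. For $Q \in \mathcal{P}$, set
\[
z_Q := \Phi \big( Q(P_{e,i}) \, F_0 \big).
\]
This is a cycle, by Proposition \ref{prop:cycle}. By Lemma \ref{lem:pairing},
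\[
c_\mathbf{s} (z_Q) = Q \big( \overline{P}_{e,i} (\mathbf{s}) \big) \, \varphi (\mathbf{s}).
\]
Suppose that the class of $z_Q$ in $H_j (\g')$ is zero. Then this polynomial vanishes on all sequences of regular points, which are Zariski dense. Since $\varphi \neq 0$, it follows that $Q=0$.

Hence $Q \mapsto [z_Q]$ embeds $\mathcal{P}$ in the image of $H_j (\g) \rightarrow H_j (\g')$. It sends the part of degree $m$ to weight $m + j + \deg F_0$. The degrees of the $2r$ generators of $\mathcal{P}$ have greatest common divisor one, so the dimension of $\mathcal{P}$ in degree $m$ is asymptotic to a positive multiple of $m^{2r-1}$. The result follows.
\end{proof}

\subsection{Proofs of the results of the Introduction}

\begin{proof}[Proof of Theorems \ref{THMA} and \ref{THMB}]
Apply Theorem \ref{thm:main} in cases (S) and (F) respectively, using Remark \ref{rem:admissible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMC}]
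Here $N \geq 3$, and we work with $\fj$ in place of $\g$. Increasing $N$ embeds $\h$ in the corresponding Lie algebra of trees with more labels, compatibly with the elements $u_{ml}$ and with the tripods. The identities of Section \ref{sect:tripods} hold there. Consequently the elements $Y(p) \in \fj$ are defined and Proposition \ref{prop:cycle} holds in $\fj$.

Section \ref{sect:cocycles} and the standard family only require $N \geq 3$. When $j$ is a multiple of $d$, the tripods $Z_i$ are not used. The proof of Theorem \ref{thm:main} therefore applies to $\fj$ and to each of its graded quotients that surjects onto $\fj/(\fj \cap \fii)$. By Remark \ref{rem:admissible}, this covers the Lie algebras in the statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
Let $\fu_g$ be the Lie algebra of the prounipotent radical of $\mathcal{G}_g$. We use the following results of Hain \cite{Hai97} (see also \cite{Hai20}), valid for $g \geq 3$.
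\begin{enumerate}
\item
After extension of scalars to $\mathbb{C}$, both $\fu_g$ and the Malcev Lie algebra of $\tor_g$ are isomorphic to the completions of their associated graded Lie algebras for the lower central series. For $\fu_g$, the isomorphism can be chosen equivariant for a Levi factor $\Sp_{2g}$.
\item
The associated graded Lie algebra of $\fu_g$ is a quotient of $\gr (\tor_g)$ through which the Johnson homomorphism factors.
\end{enumerate}
The continuous cohomology of such a completion is the graded dual of the homology of the graded Lie algebra. Thus the first statement of the Corollary follows from Theorem \ref{THMA}.

The associated graded Lie algebra of $\fu_g$ is an admissible quotient in case (S), so Theorem \ref{thm:main} applies to it. A cycle $z_Q$ of weight $k$ has depth $j$. Hence the one-parameter subgroup $(a_0, b_0) \mapsto (\lambda a_0, \lambda^{-1} b_0)$ multiplies it by $\lambda^{k-j}$. These exponents are unbounded, so infinitely many irreducible representations occur in $H^j (\fu_g)$. The second statement follows from the isomorphism $H^j (\mathcal{G}_g; M) \cong (H^j (\fu_g) \otimes M)^{\Sp_{2g}}$.
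\end{proof}

\begin{rem}
The cocycles $c_s$ need $d$ arguments in order to form a determinant, so the construction gives nothing in degrees less than $d$. We do not know whether $H_j(\g)$ is finite-dimensional for all $j<d$.
\end{rem}

\end{document}
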